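\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{{\bf Remark}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\bu}{\mathbf u}
\newcommand{\ba}{\mathbf a}
\newcommand{\bp}{\mathbf p}
\newcommand{\bh}{\mathbf h}
\newcommand{\lcm}{\operatorname{lcm}}

\begin{document}

\title[Long gaps of prescribed length]{Long gaps of every prescribed length between values of binary quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $s_1<s_2<\ldots$ be the positive integers represented by some binary quadratic form of a fixed fundamental discriminant $D\ne1$, positive or negative. We show that for large $X$ \emph{every} positive integer
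\[
 g\le c_D\log X\,\frac{\log_4X}{\sqrt{\log_5X}}
\]
is equal to a gap $s_{n+1}-s_n$ with $s_{n+1}\le X$, where $\log_k$ is the iterated logarithm. Hence the limit points of $(s_{n+1}-s_n)/\log s_n$ fill all of $[0,\infty]$. Richards and later authors had bounded the largest limit point from below by a constant that decays with $|D|$. Our result also covers finite families of discriminants with a common inert prime. Finally, we find $(1-o(1))\log X$ consecutive integers below $X$ that are missed by all positive definite forms with $|D|\le\log X/\log\log X$ at once.
\end{abstract}
\maketitle

\section{Introduction}

Write $s_1<s_2<\ldots$ for the positive integers that are sums of two squares. Improving on Erd\H{o}s \cite{Erdos}, Richards \cite{Richards} proved that
\begin{equation}
\label{limsup}
 \limsup_{n\to\infty}\frac{s_{n+1}-s_n}{\log s_n}
\end{equation}
is at least $1/4$. Dietmann and Elsholtz \cite{DE} raised the constant to $195/449$. It was doubled to $390/449$ in \cite{KK} and in their joint paper with Kalmynin, Konyagin and Maynard \cite{DEKKM}.

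One can ask the same question about the integers represented by at least one form of a given fundamental discriminant $D$. For this sequence Richards bounded \eqref{limsup} from below by $1/|D|$, and Dietmann and Elsholtz by
\[
 \frac{\varphi(|D|)}{2|D|(1+\log\varphi(|D|))}.
\]
After \cite{DEKKM}, the most recent work known to us is that of \.Zmija \cite{Zmija}. He allows a finite set $\cD$ of discriminants in which no product of an odd number of members is a square. With $\Delta=\lcm\{|D|:D\in\cD\}$, his lower bound is
\[
 \frac1{\log\Delta+\log\log\Delta+\log\log\log\Delta+4}.
\]

These results produce some gap longer than a fixed multiple of $\log s_n$, and they do not locate its endpoints. We show that all lengths occur exactly, in a range that exceeds every such multiple. Put
\[
 G(X)=\log X\,\frac{\log_4X}{\sqrt{\log_5X}}.
\]

\begin{theorem}
\label{squares}
There is a constant $c>0$ with the following property. If $X$ is sufficiently large, then for every positive integer $g\le cG(X)$ the interval $[cX,X]$ contains two consecutive sums of two squares whose difference is $g$.
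\end{theorem}

This is the case $\cD=\{-4\}$ of our main result.

\begin{theorem}
\label{forms}
Let $\cD$ be a finite non-empty set of fundamental discriminants, and suppose that some prime $b$ satisfies $(\frac Db)=-1$ for all $D\in\cD$. Let $s_1<s_2<\ldots$ be the positive integers represented by at least one binary quadratic form with discriminant in $\cD$. Then there is $c=c(\cD)>0$ such that, for all sufficiently large $X$ and every positive integer $g\le cG(X)$, some $n$ satisfies
\[
 s_{n+1}-s_n=g,\qquad cX\le s_n<s_{n+1}\le X.
\]
\end{theorem}

The hypothesis holds for any single discriminant $D\ne1$ and for any finite set of negative ones. More generally it follows from \.Zmija's condition, by \cite[Lemma A.1]{MS} and Dirichlet's theorem. Taking $g=\lfloor\tau\log X\rfloor+1$ for a fixed $\tau\ge0$, or $g=\lfloor cG(X)\rfloor$, gives the following.

\begin{corollary}
For each sequence in Theorem \ref{forms}, the set of limit points of $(s_{n+1}-s_n)/\log s_n$ is $[0,\infty]$. In particular \eqref{limsup} is infinite for every fundamental discriminant $D\ne1$.
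\end{corollary}

It is useful to recall why Richards's construction works. If $4N+1$ is divisible by high powers of all primes $p\equiv3\pmod4$ up to $4y$, then these primes divide $N+j$ and $4j-1$ to the same power for $1\le j\le y$. One of them divides $4j-1$ to an odd power, so $N+j$ is not a sum of two squares. Thus $N$ imitates the fraction $-1/4$. For general $D$ he uses a fraction with denominator $|D|$, and this is why the constants decay.

For negative $D$ no denominator is needed, because a change of sign has the same effect. If $t$ is highly divisible, then $t-j=j(t/j-1)$, and the second factor is congruent to $-1$ modulo $D$. This gives a result that is uniform in the discriminant.

\begin{theorem}
\label{uniform}
Let $0<\varepsilon<1$ and let $X$ be sufficiently large in terms of $\varepsilon$. Then $[1,X]$ contains more than $(1-\varepsilon)\log X$ consecutive integers, none of which is represented by any positive definite integral binary quadratic form whose discriminant is composed of primes at most $\log X/\log_2X$.
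\end{theorem}

\begin{remark}
A random model suggests that the largest gap between sums of two squares up to $X$ is roughly $(\log X)^{3/2}$. We fall far short of this. Our method does not even give a power of $\log_2X$ in $G(X)$.
\end{remark}

The proof of Theorem \ref{forms} has three steps.

First, we construct a polynomial $f(v,w)$ such that $f$ and $f+g$ are both values of a principal form. This provides the endpoints. Identities of this kind are classical; see \cite{BD} for pairs of values at a fixed distance.

Secondly, we restrict $(v,w)$ to a residue class on which $f$ imitates a fraction with denominator $b$ at almost all primes up to $\frac1{100}\log X$. This excludes all but $O(\log X\log_4X/\log_2X)$ of the integers between the endpoints.

Thirdly, each remaining integer must be given an inert prime factor. The Chinese Remainder Theorem does this for only $O(\log X/\log_2X)$ of them before the modulus exceeds $X$. We therefore assign a set of primes to a set of integers \emph{without specifying which prime divides which integer}. Such a condition has a large modulus but also a large density. The $q$-analogue of van der Corput's method, due to Heath-Brown \cite{HB} and iterated by Graham and Ringrose \cite{GR}, shows that an intersection of a few periodic sets is almost orthogonal to certain divisor sums. With a suitable signed weight this allows one more condition to be imposed, and we iterate.

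The idea of treating the integers left over from a congruence construction by truncated products of mean-zero divisor functions is taken from OpenAI's work on prime gaps \cite{OpenAI}; see also \cite{Radomskii}. There all moduli stay below the length of the range of summation, whereas ours do not.

\smallskip
\emph{Notation:} We write $\log_k$ for the $k$-fold iterated logarithm, $v_p$ for the $p$-adic valuation, $(\frac D\cdot)$ for the Kronecker symbol, and $\E$ for an average. A prime $p$ is \emph{inert} for $D$ if $(\frac Dp)=-1$. A subset of $\Z^2$ has \emph{period} $q$ if it is a union of cosets of $q\Z^2$. The main parameters are listed in appendix \ref{table}.

\section{Covering beyond the Chinese Remainder Theorem}
\label{cover}

Fix a set $\cP$ of primes such that $\cP_Y=\cP\cap(Y,2Y]$ satisfies
\begin{equation}
\label{pool}
 \#\cP_Y\ge Y/(\log Y)^2
\end{equation}
for all large $Y$. Throughout this section $U$ is an integer, sufficiently large in terms of $\cP$, and
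\[
 \lambda=\log U,\quad \ell=\log\lambda,\quad
 \sigma=\Big\lfloor\frac{\log_4U}{10}\Big\rfloor,\quad M=2^\sigma,\quad
 r=\Big\lfloor\frac{\lambda}{M^3\ell}\Big\rfloor.
\]
Thus $M\to\infty$, while $M\le(\log\ell)^{1/10}$. Let $\cB=(U,2U]^2\cap\Z^2$.

Let $H$ be a finite set. For each $h\in H$ and each $p\in\cP$ with $p>\lambda\ell$, suppose that we are given a set $V_{p,h}\subset\Z^2$ of period $p^2$ and density $\delta_{p,h}$, such that
\begin{equation}
\label{axioms}
 \delta_{p,h}\ge\frac1{4p},\qquad V_{p,h}\cap V_{p,h'}=\emptyset\quad(h\ne h').
\end{equation}
We say that $\bu$ \emph{covers} $h$ if $\bu\in V_{p,h}$ for some $p$. Our aim is to find a point of $\cB$ that covers all of $H$. Define
\[
 \eta_{p,h}=\delta_{p,h}^{-1}1_{V_{p,h}}-1.
\]
This function has mean zero, and its absolute value has mean at most $2$. If $p\in\cP_Y$, and if $J\subset H$ has $R$ elements with $1\le R\le Y$, then \eqref{axioms} gives the pointwise bounds
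\begin{equation}
\label{pointwise}
 |\eta_{p,h}|\le8Y,\qquad
 \E_{h\in J}|\eta_{p,h}|\le\frac{9Y}R,\qquad
 \E_{h\in J}|1+\eta_{p,h}|\le\frac{9Y}R.
\end{equation}
We shall also use the following fact. If $m\le R/2$, then a uniformly random tuple of $m$ distinct elements of a set of size $R$ takes each value with probability at most $(2/R)^m$. So in an average of a non-negative quantity its entries may be replaced by independent ones, at the cost of a factor $2^m$.

Call $T\subset\Z^2$ \emph{$Y$-admissible} if $T=C_1\cap\ldots\cap C_\sigma$, where each $C_i$ has a period $q_i\le U^{1/2}$ with no prime factor larger than $Y$. The first lemma is the standard differencing step.

\begin{lemma}
\label{vdc}
Let $T$ be as above, and let $F:\Z^2\to\mathbb R$ be bounded. Put
\[
 \Gamma=\E\prod_{\omega\in\{0,1\}^\sigma}F(\bu_\omega),\qquad
 \bu_\omega=\bu+\sum_{i=1}^\sigma q_i\ba_i^{(\omega_i)},
\]
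where $\bu$ runs over $\cB$ and each $\ba_i^{(0)},\ba_i^{(1)}$ runs over $[1,U^{1/4}]^2\cap\Z^2$. Then $\Gamma\ge0$ and
\[
 |\E_{\cB}1_TF|\le\Gamma^{1/M}+4\sigma U^{-1/4}\|F\|_\infty.
\]
\end{lemma}

\begin{proof}
Translating $\cB$ by $\sum q_i\ba_i$, whose coordinates are at most $\sigma U^{3/4}$, changes the average by at most the second term. Average over $\ba_1,\ldots,\ba_\sigma$, and fix $\bu$. The factor $1_{C_i}(\bu+\sum_kq_k\ba_k)$ does not depend on $\ba_i$.

For $i=1,\ldots,\sigma$ in turn, apply the Cauchy--Schwarz inequality in all variables other than $\ba_i$. This removes all copies of the $i$-th factor and replaces $\ba_i$ by two independent copies. The result is
\[
 \Big|\E_{\ba}(1_TF)\Big(\bu+\sum q_i\ba_i\Big)\Big|^M
 \le\E_{\ba^{(0)},\ba^{(1)}}\prod_\omega F(\bu_\omega).
\]
Now average over $\bu$ and use H\"older's inequality.
\end{proof}

We apply this to functions of the form
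\begin{equation}
\label{defF}
 F=\E_{\bp,\bh}\prod_{i=1}^m\eta_{p_i,h_i}.
\end{equation}
Here $\bp$ is a uniformly random tuple of distinct primes in $\cP_Y$. The tuple $\bh$ is independent of $\bp$ and is of one of two types:
\begin{itemize}
\item[(a)] a uniformly random tuple of distinct elements of a set $J\subset H$ of size $R\ge2m$;
\item[(b)] a fixed tuple in $H^m$, with repetitions allowed. In this case we put $R=1$.
\end{itemize}

\begin{lemma}
\label{orthogonal}
Suppose that $m\ge1$, $Y\ge\max(\lambda\ell,R)$, $\#\cP_Y\ge2m$ and $(8Y)^{Mm}\le U^{1/30}$. If $T$ is $Y$-admissible and $F$ is given by \eqref{defF}, then
\[
 |\E_{\cB}1_TF|\le\rho^m+2U^{-1/(10M)},
\]
where
\[
 \rho=400M\max(1,m/R)(\log Y)^2(R/Y)^{1/M}.
\]
\end{lemma}

\begin{proof}
Insert \eqref{defF} into $\Gamma$, using an independent copy of $(\bp,\bh)$ for each $\omega$. This gives an average of products of $t=Mm$ factors $\eta_{p,h}(\bu_\omega)$. Each product is bounded by $(8Y)^t\le U^{1/30}$. In each of the $4\sigma+2$ integer variables it has a period of at most $(2Y)^{2t}\le U^{1/15}$. Let $\Gamma^*$ be the expression obtained by averaging each product over complete periods. Then
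\[
 |\Gamma-\Gamma^*|\ll\sigma U^{1/10-1/4}.
\]
By Lemma \ref{vdc} it is therefore enough to prove that $|\Gamma^*|\le\rho^t$.

Fix the $t$ primes, and suppose that they take $\nu$ distinct values. The primes belonging to one $\omega$ are distinct, so $\nu\ge m$. The complete average factorises over the distinct primes, and it vanishes if some prime occurs only once. We may thus assume that each occurs at least twice, so that $\nu\le t/2$.

Take absolute values. In case (a), make the $t$ entries $h$ independent, losing a factor $2^t$, and average over them. In both cases each factor is now a non-negative function of some $\bu_\omega$ modulo $p^2$. It has mean at most $2$, and by \eqref{pointwise} it is bounded by $A=9Y/R$.

Factors with the same prime $p$ belong to different $\omega$. Since $p\nmid q_1\cdots q_\sigma$, any two of the points $\bu_\omega$ are independent and uniform modulo $p^2$. Hence a prime that occurs $k\ge2$ times contributes at most $4A^{k-2}$. The total for our fixed primes is therefore at most
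\[
 2^t4^\nu A^{t-2\nu}\le4^tA^{t-2\nu}.
\]

Let $N=\#\cP_Y$. The probability that the primes take exactly $\nu$ values is at most
\[
 \binom N\nu\nu^t\Big(\frac2N\Big)^t\le(2e)^t\Big(\frac tN\Big)^{t-\nu}.
\]
By \eqref{pool} we have $tA/N\le\Theta$, where $\Theta=9M\max(1,m/R)(\log Y)^2$. Since $A,\Theta\ge1$, it follows that
\[
 |\Gamma^*|\le(8e)^t\sum_{m\le\nu\le t/2}\Big(\frac{tA}N\Big)^{t-\nu}A^{-\nu}
 \le(16e\Theta)^tA^{-m}\le\rho^t.\qedhere
\]
\end{proof}

\begin{lemma}
\label{covering}
Suppose that \eqref{axioms} holds and that
\begin{equation}
\label{sizeH}
 \#H\le\frac{\log U\,\log_4U}{300\log_2U}.
\end{equation}
Then some $\bu\in\cB$ covers every $h\in H$.
\end{lemma}

\begin{proof}
By \eqref{sizeH} we have $\#H\le M^4r$. For $0\le i\le M^4$ put
\[
 \alpha_i=3(7M)^i\log\ell,\qquad Y_i=r\exp(2M\alpha_i).
\]
Since $M^4\log(7M)=o(\log\ell)$, we have $\alpha_i\le\sqrt\ell$. Consequently
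\[
 \lambda\ell^4\le Y_i\le\lambda^2,\qquad \#\cP_{Y_i}\ge4r,
\]
and each $Y_i$ is at least twice the preceding one. As $r\ell\le\lambda/M^3$, we also have
\begin{equation}
\label{error}
 2^{9r}\cdot2U^{-1/(10M)}\le\tfrac14\exp(-r\sqrt\ell).
\end{equation}

We construct sets $T_i\subset\Z^2$ and $J_i\subset H$ such that
\begin{itemize}
\item[(i)] $\#J_i=\#H-ir$, and every point of $T_i$ covers all of $H\setminus J_i$;
\item[(ii)] $T_i$ is an intersection of $i$ sets, each having a period that is at most $\exp(6r\ell)$ and has no prime factor larger than $Y_i$;
\item[(iii)] $\E_{\cB}1_{T_i}\ge\exp(-r\alpha_i)$.
\end{itemize}
We start with $T_0=\Z^2$ and $J_0=H$.

Property (ii) implies that $T_i$ is $Y_i$-admissible. Indeed, each period is at most $U^{1/4}$, so the periods can be collected into groups with product at most $U^{1/2}$, all but one of which have product at least $U^{1/4}$. Since $ir\le\#H$, the number of groups is at most $24\ell\,\#H/\lambda+1\le\sigma$. If there are fewer than $\sigma$, we add copies of $\Z^2$.

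\smallskip
\noindent
\textbf{Case I:} $R=\#J_i\ge4r$. We construct $T_{i+1}$ and $J_{i+1}$. Write $Y=Y_i$ and $\alpha=\alpha_i$.

Let $\beta_k=(-1)^k\binom{r+k-1}k$ be the Taylor coefficients of $(1+z)^{-r}$. Then $\sum_{k<r}|\beta_k|\le4^r$, and
\[
 (1+z)^r\sum_{0\le k<r}\beta_kz^k=1+\sum_{r\le m<2r}c_mz^m,\qquad\sum_m|c_m|\le8^r.
\]
For a tuple $\bp$ of $2r$ distinct primes in $\cP_Y$ define
\[
 W_{\bp}=\E_{\bh}\bigg(\prod_{n=1}^r(1+\eta_{p_n,h_n})\bigg)
 \bigg(\sum_{0\le k<r}\beta_k\prod_{n=r+1}^{r+k}\eta_{p_n,h_n}\bigg),
\]
where $\bh$ runs over the tuples of $2r$ distinct elements of $J_i$. Any subtuple of a uniformly random tuple of distinct elements is again such a tuple. Expanding therefore gives
\[
 \E_{\bp}W_{\bp}=1+\sum_{r\le m<2r}c_mF_m,
\]
where $F_m$ is the function \eqref{defF} of type (a).

Lemma \ref{orthogonal} applies to each $F_m$, because $(8Y)^{2Mr}\le\exp(6\lambda/M^2)\le U^{1/30}$. Using $R\le M^4r$ and $e^\alpha\ge\ell^3$, we find that
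\[
 \rho\le400M(2\ell)^2M^{4/M}e^{-2\alpha}\le\tfrac1{32}e^{-\alpha}.
\]
Hence $8^r\rho^r\le\frac14e^{-r\alpha}$. Together with (iii) and \eqref{error}, this shows that some $\bp$ satisfies
\begin{equation}
\label{positive}
 \E_{\cB}1_{T_i}W_{\bp}\ge\tfrac12e^{-r\alpha}.
\end{equation}

Fix this $\bp$. Making the $h_n$ independent and using \eqref{pointwise}, we obtain
\[
 |W_{\bp}|\le4^r2^{2r}(9Y/R)^{2r}=(36Y/R)^{2r}.
\]
Moreover, $1+\eta_{p,h}$ vanishes outside $V_{p,h}$. So $W_{\bp}$ is supported on the union of the sets
\[
 C(J')=\bigcap_{h\in J'}\bigcup_{n=1}^rV_{p_n,h}\qquad(J'\subset J_i,\ \#J'=r).
\]
There are at most $(eR/r)^r$ of these. By \eqref{positive}, one of them satisfies
\[
 \E_{\cB}1_{T_i\cap C(J')}
 \ge\frac{e^{-r\alpha}}2\Big(\frac R{36Y}\Big)^{2r}\Big(\frac r{eR}\Big)^r
 \ge e^{-r\alpha}\Big(\frac rY\Big)^{3r}\ge e^{-7Mr\alpha}.
\]
Put $T_{i+1}=T_i\cap C(J')$ and $J_{i+1}=J_i\setminus J'$. The set $C(J')$ has period $(p_1\cdots p_r)^2\le\exp(6r\ell)$, and $p_n\le2Y_i\le Y_{i+1}$. Thus (i)--(iii) hold for $i+1$.

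\smallskip
\noindent
\textbf{Case II:} $\#J_i<4r$. We reach this case after at most $M^4$ steps. If $J_i$ is empty, any point of $T_i\cap\cB$ will do. Otherwise take $Y=\lambda^{3M}$, so that $T_i$ is $Y$-admissible.

Introduce a variable $z_h$ for each $h\in J_i$. Let $S$ be the sum of the terms of total degree less than $r$ in the power series $\prod_h(1+z_h)^{-1}$. It has at most $2^{5r}$ terms, each with coefficient $\pm1$. Hence
\[
 S\prod_{h\in J_i}(1+z_h)-1
\]
involves only monomials of degree between $r$ and $5r$, and the absolute values of its coefficients sum to at most $2^{9r}$.

On polynomials of degree at most $5r$ define a linear map $\mathcal L$ by $\mathcal L(1)=1$ and
\[
 \mathcal L(z_{h_1}\cdots z_{h_m})=\E_{\bp}\prod_{n=1}^m\eta_{p_n,h_n}.
\]
This is the function \eqref{defF} of type (b), and it does not depend on the order of the $h_n$. Let
\[
 W=\mathcal L\Big(S\prod_{h\in J_i}(1+z_h)\Big).
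\]
As in Case I, the contribution of each monomial of $S$ can be written as an average over distinct primes of products that contain a factor $1+\eta_{p_h,h}$ for every $h\in J_i$. Therefore $W(\bu)=0$ unless $\bu$ covers all of $J_i$.

For $m\le5r$ we have $(8Y)^{Mm}\le\exp(20\lambda/M)\le U^{1/30}$, so Lemma \ref{orthogonal} applies, with
\[
 \rho\le400M\cdot5r\,(3M\ell)^2\lambda^{-3}\le e^{-\ell}.
\]
From (iii) and \eqref{error} we conclude that
\[
 \E_{\cB}1_{T_i}W\ge\tfrac34\exp(-r\sqrt\ell)-2^{9r}e^{-r\ell}>0.
\]
So some $\bu\in T_i\cap\cB$ covers $J_i$, and by (i) it covers $H$.
\end{proof}

\section{Gaps of prescribed length between values of binary quadratic forms}
\label{gaps}

This section proves Theorem \ref{forms}, and with it Theorem \ref{squares}. Implied constants may depend on $\cD$ but not on $g$. We begin with a familiar fact.

\begin{lemma}
\label{inert}
If $(\frac Dp)=-1$, then $p$ divides every non-zero value of an integral binary quadratic form of discriminant $D$ to an even power.
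\end{lemma}

\begin{proof}
The form has no non-trivial zero modulo $p$. So if $p$ divides a value, it divides both variables, and we may remove a factor $p^2$ and repeat.
\end{proof}

For a fundamental discriminant $D$ and $n\ge1$, put $\psi_D(n)=(\frac D{n'})$, where $n'$ is the largest divisor of $n$ coprime to $D$. This function is completely multiplicative. It equals $-1$ exactly when $n$ has an odd number of inert prime factors, counted with multiplicity. The symbol $(\frac D\cdot)$ is a character modulo $|D|$, and $v_p(D)\le3$ for all $p$. Hence, for $m,n\ge1$,
\begin{equation}
\label{psi}
 \psi_D(n)=\psi_D(m)\quad\text{if }n\equiv m\pmod{p^{v_p(m)+3}}\text{ for all }p\mid D.
\end{equation}

Let $\Delta=\lcm\{|D|:D\in\cD\}$. All primes congruent to $b$ modulo $\Delta$ are inert for every $D\in\cD$. In particular we may assume that $b$ is odd. Put $p_0=\max(64,b,\Delta)$.

Next we construct the endpoints. Fix $D_1\in\cD$, and let $d$ be the squarefree one of the numbers $D_1$ and $D_1/4$. Given $g\ge1$, choose $\kappa\in\{1,2\}$ and $v_0\in\{0,1\}$ as follows:
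\[
 (\kappa,v_0)=
 \begin{cases}
 (1,0)&\text{if $g$ is odd},\\
 (1,1)&\text{if $g$ is even and $d$ is odd},\\
 (2,\ g/2\bmod2)&\text{if $g$ and $d$ are even}.
 \end{cases}
\]
Define
\[
 \xi=\frac{g-\kappa^2+dv^2+2dvw}{2\kappa},\qquad f(v,w)=\xi^2-dw^2.
\]
In each case the substitution $v=v_0+2v'$ turns $\xi$ into a polynomial in $v'$ and $w$ with integer coefficients. By the definition of $\xi$,
\begin{equation}
\label{endpoints}
 f(v,w)+g=(\xi+\kappa)^2-d(w+v)^2.
\end{equation}
So for $v\equiv v_0\pmod2$, both $f$ and $f+g$ are norms from $\Z[\sqrt d]$. They are therefore values of the principal form of discriminant $D_1$.

\begin{lemma}
\label{large}
Let $p>p_0$ and $p\nmid a(a+g)$. Then at least $p/2$ pairs $(v,w)$ modulo $p$ satisfy $f(v,w)\equiv a$ and $\partial f/\partial w\not\equiv0\pmod p$.
\end{lemma}

\begin{proof}
Put $\gamma=\kappa^2-dv^2$ and $Z=2\gamma w-v(g-\gamma)$. Multiplicativity of the norm gives
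\[
 4\gamma f=4(\kappa\xi-dvw)^2-4d(\kappa w-v\xi)^2=(g-\gamma)^2-dZ^2/\kappa^2,
\]
and hence $\partial f/\partial w=-dZ/\kappa^2$. So a value of $v$ with $\gamma\not\equiv0$ yields two of the required pairs whenever
\[
 \Pi(v)=d\big((g-\gamma)^2-4a\gamma\big)
\]
is a non-zero square modulo $p$.

As a quadratic in $\gamma$, the expression in brackets has discriminant $16a(a+g)\not\equiv0$. Over $\overline{\mathbb F}_p$ we thus have
\[
 \Pi(v)=d(\kappa^2-\gamma_1-dv^2)(\kappa^2-\gamma_2-dv^2),\qquad\gamma_1\ne\gamma_2.
\]
The two quadratic factors are coprime and at least one is squarefree, so $\Pi$ is not a constant times a square. For such a quartic, Weil's bound (see \cite[Chapter 11]{IK}) gives $|\sum_v(\frac{\Pi(v)}p)|\le3\sqrt p$. At most four $v$ have $\Pi(v)\equiv0$, and at most two have $\gamma\equiv0$. The number of pairs is therefore at least $p-3\sqrt p-8\ge p/2$.
\end{proof}

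\begin{lemma}
\label{small}
There is a residue class $j_0$ modulo an integer $q_0\ll1$ composed of primes at most $p_0$, such that the following holds for all $j\equiv j_0\pmod{q_0}$. We have $b\nmid j$, and for each prime $p\le p_0$ other than $b$, the equation $bf(v_0,w)=j$ has a solution $w\in\Z_p$.
\end{lemma}

\begin{proof}
The polynomial $f_0(w)=f(v_0,w)$ is quadratic and has integer coefficients. Its leading coefficient $a_2=-d(\kappa^2-dv_0^2)/\kappa^2$ is non-zero and $O(1)$. Let $\tau_p=v_p(2a_2)$. Since $f_0'(1)-f_0'(0)=2a_2$, some $w_p\in\{0,1\}$ satisfies $v_p(f_0'(w_p))\le\tau_p$. By Hensel's lemma the equation is soluble as soon as $j\equiv bf_0(w_p)\pmod{p^{2\tau_p+1}}$. Combine these congruences with $j\equiv1\pmod b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}]
Let $c>0$ be small in terms of $\cD$, let $X$ be large, and put
\[
 x=\tfrac1{100}\log X,\qquad y=cG(X),\qquad K=(b+2)y/x.
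\]
Then $K\le\log_4X$. Let $1\le g\le y$.

We use Brun's sieve in the following form (see \cite[Chapter 6]{IK}). There is an absolute $\theta>0$ such that, for large $N$, one cannot cover $N$ consecutive integers by two residue classes modulo each odd prime $p\le N^\theta$. Apply this to the progression of Lemma \ref{small}. We obtain $j\in(y,2y]$ with $j\equiv j_0\pmod{q_0}$, such that all members of
\[
 E=\{p>p_0:\ p\mid j(j+bg)\}
\]
exceed $y^{\theta/2}$. In particular $\#E\ll1$. Define
\[
 Q=\prod_{\substack{p\le x\\p\ne b,\ p\notin E}}p^{e_p},\qquad
 e_p=\Big\lfloor\frac{\log((b+2)y)}{\log p}\Big\rfloor+3.
\]
The prime number theorem gives $\log Q\le(4+o(1))x$, so $Q\le X^{1/20}$.

The congruence $bf(v,w)\equiv j\pmod{p^{e_p}}$ is soluble for every $p\mid Q$. For $p\le p_0$ this follows from Lemma \ref{small}, with $v=v_0$. For $p>p_0$ it follows from Hensel's lemma and Lemma \ref{large} with $a\equiv j/b$, because $p\notin E$. Hence there are $v_1,w_1\in[0,2Q)$, with $v_1\equiv v_0\pmod{2^{e_2+1}}$, such that the integer polynomial
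\[
 \Phi(\bu)=f(v_1+2Qu_1,\,w_1+2Qu_2)
\]
satisfies
\begin{equation}
\label{imitate}
 b(\Phi(\bu)+h)\equiv j+bh\pmod Q\qquad(\bu\in\Z^2,\ h\in\Z).
\end{equation}

Let $U=\lfloor c_1X^{1/4}/Q\rfloor$, where $c_1>0$ is a small constant depending on $\cD$. Then $X^{1/6}\le U\le X$. For $\bu\in\cB$ both arguments of $f$ lie in $[2QU,6QU]$, so $|\xi|\asymp(QU)^2$ and $\Phi(\bu)\asymp(QU)^4$. For suitable $c_1$ and small $c$ we thus have
\begin{equation}
\label{location}
 cX\le\Phi(\bu)<\Phi(\bu)+g\le X\qquad(\bu\in\cB).
\end{equation}
By the definition of $f$ and \eqref{endpoints}, both $\Phi(\bu)$ and $\Phi(\bu)+g$ belong to the sequence $(s_n)$. It remains to choose $\bu$ so that they are consecutive members.

Let $H$ be the set of $h$ with $0<h<g$ for which at least one of the following holds:
\begin{itemize}
\item[(A)] $j+bh$ is divisible by a prime in $E$;
\item[(B)] $j+bh=qk$, where $q>x$ is prime and, for some $D\in\cD$, every prime inert for $D$ divides $k$ to an even power.
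\end{itemize}

We claim that if $0<h<g$ and $h\notin H$, then $\Phi(\bu)+h$ does not belong to the sequence for any $\bu\in\cB$. Suppose instead that it is represented by a form of discriminant $D\in\cD$, and put $m=j+bh$. Since $m\le(b+2)y$, we have $v_p(m)\le e_p-3$ for all $p\mid Q$. So \eqref{imitate} gives $v_p(m)=v_p(\Phi(\bu)+h)$ for these primes. By Lemma \ref{inert}, this valuation is even when $p$ is inert.

All prime factors of $D$ divide $Q$. Therefore \eqref{psi}, \eqref{imitate} and Lemma \ref{inert} give
\[
 \psi_D(m)=\psi_D(b)\,\psi_D(\Phi(\bu)+h)=-1.
\]
Thus some inert prime $q$ divides $m$ to an odd power, and $q\nmid Q$. Now $b\nmid m$ and (A) fails, so every prime factor of $m$ up to $x$ divides $Q$. It follows that $q>x$. Then $k=m/q\le K<x$, so all prime factors of $k$ divide $Q$, and the inert ones occur to even powers. This is (B), a contradiction, and the claim follows.

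The number of $h$ satisfying (A) is $O(y^{1-\theta/2})$. For each $D$, Chebyshev's bound and Mertens' theorem in arithmetic progressions show that the number satisfying (B) is
\[
 \ll\frac y{\log y}\prod_{\substack{p\le K\\(\frac Dp)\ne-1}}\Big(1-\frac1p\Big)^{-1}
 \prod_p\Big(1-\frac1{p^2}\Big)^{-1}\ll\frac{y\sqrt{\log K}}{\log y}.
\]
Hence
\[
 \#H\ll c\,\frac{\log X\,\log_4X}{\log_2X},
\]
with an implied constant independent of $c$. So \eqref{sizeH} holds if $c$ is small enough.

Let $\cP$ be the set of primes congruent to $b$ modulo $\Delta$. It satisfies \eqref{pool}. For $h\in H$ and $p\in\cP$ with $p>\log U\log_2U$, put
\[
 V_{p,h}=\{\bu\in\Z^2:\ v_p(\Phi(\bu)+h)=1\}.
\]
These sets have period $p^2$. Since $p>y>x$, they are disjoint for fixed $p$, and $p$ divides neither $2Q$ nor $h(g-h)$. By Lemma \ref{large} with $a=-h$, the polynomial $\Phi+h$ has at least $p/2$ non-singular zeros modulo $p$. Each of them has $p^2-p$ lifts modulo $p^2$ that lie in $V_{p,h}$. The density of $V_{p,h}$ is therefore at least $\frac1{2p}(1-\frac1p)\ge\frac1{4p}$, and \eqref{axioms} holds.

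Lemma \ref{covering} now provides $\bu\in\cB$ such that, for every $h\in H$, some prime of $\cP$ divides $\Phi(\bu)+h$ exactly once. By Lemma \ref{inert}, none of these integers belongs to the sequence. So $\Phi(\bu)$ and $\Phi(\bu)+g$ are consecutive members, and \eqref{location} completes the proof.
\end{proof}

\section{Long gaps common to many positive definite forms}

To avoid squaring the large primes we use a device from \cite{KK} and \cite{DEKKM}, namely the choice of a small extra multiplier.

\begin{proof}[Proof of Theorem \ref{uniform}]
Put
\[
 y=\lfloor(1-\varepsilon)\log X\rfloor+1,\qquad z=\frac y{\sqrt{\log y}},
\]
and
\[
 P_0=4\prod_{p\le z}p,\qquad P=P_0\lcm(1,\ldots,y).
\]
Then $z\ge\log X/\log_2X$, and $\log P=(1+o(1))y$ by the prime number theorem.

The number of pairs $(p,j)$ with $p>z$ prime, $1\le j\le y$ and $p\mid j$ is at most
\[
 y\sum_{z<p\le y}\frac1p\ll\frac{y\log_2y}{\log y}=o(z).
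\]
For each such pair, at most one positive integer $a\le z$ satisfies $p\mid aP/j-1$. Choose an $a$ for which this never happens, and let $t=aP$. Then $y<t\le X$.

For $1\le j\le y$ write $t-j=jk$, so that $k=t/j-1\equiv-1\pmod{P_0}$. By this congruence and the choice of $a$, the integers $j$ and $k$ are coprime.

Let $D<0$ be a discriminant composed of primes at most $z$, and write $D=D_0m^2$ with $D_0$ fundamental. Then $D_0\mid P_0$, and $k$ is coprime to $D$. The character $(\frac{D_0}\cdot)$ is odd, so
\[
 \Big(\frac Dk\Big)=\Big(\frac{D_0}k\Big)=-1.
\]
Hence some prime inert for $D$ divides $k$, and therefore $t-j$, to an odd power. By Lemma \ref{inert}, no form of discriminant $D$ represents any of $t-y,\ldots,t-1$.
\end{proof}

\appendix
\section{Table of parameters}
\label{table}

The following quantities are used in sections \ref{cover} and \ref{gaps}.

\begin{center}
\begin{tabular}{ll}
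$U$, $\lambda$, $\ell$ & side length of the box $\cB$, $\log U$, $\log_2U$\\
$\sigma$, $M=2^\sigma$ & number of differencing steps, number of points $\bu_\omega$\\
$r$ & number of elements of $H$ covered in one step\\
$Y_i$ & size of the primes used in step $i$\\
$\exp(-r\alpha_i)$ & lower bound for the density of $T_i$ in $\cB$\\
$y$ & upper bound for the prescribed gap $g$\\
$x$ & upper bound for the primes dividing $Q$\\
$j/b$ & the fraction that $\Phi$ imitates modulo $Q$\\
$H$ & positions in the gap not excluded by \eqref{imitate}
\end{tabular}
\end{center}

\end{document}
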